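\documentclass{amsart}
\usepackage{amssymb}

\def\tr{\mathop{\mathrm{tr}}\nolimits}
\def\Ex{\mathop{\mathrm{Ex}}\nolimits}
\def\dist{\mathop{\mathrm{dist}}\nolimits}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cN{\mathcal{N}}
\def\rd{\mathrm{d}}
\def\TF{\mathrm{TF}}
\def\HF{\mathrm{HF}}
\newcommand{\cz}{\mathbb{C}}
\newcommand{\nz}{\mathbb{N}}
\newcommand{\rz}{\mathbb{R}}
\newcommand{\gz}{\mathbb{Z}}
\newcommand{\wick}[1]{{:}\,#1\,{:}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title[Shell Structure of Heavy Ions]{The Shell Structure of Heavy Ions: Aufbau Principle and Koopmans' Formula Below the Subshell Spacing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $N$ Schr\"odinger electrons and a nucleus of large charge $Z$, with $N/Z$ in a compact subset of $(0,1)$. We prove that the central field model describes the exact ground state down to individual subshells. A typical subshell holds about $Z^{1/3}$ electrons, and the mean spacing of the subshells is of order $Z^{2/3}$. Outside a band of width $Z^{2/3-\delta}$ around the Fermi level, at most $Z^{1/3-\delta}$ electrons violate the Aufbau principle. For almost all $N$, Koopmans' formula gives the exact ionization energy up to $Z^{2/3-\delta}$. Both statements require a precision finer than the expected size of the correlation energy. We reach it by showing that this energy does not depend on how the levels next to the Fermi level are filled.
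\end{abstract}
\maketitle

\section{Introduction}

The total energy of heavy atoms is well understood. Lieb and Simon \cite{LS} identified its leading term, of order $Z^{7/3}$. The Scott term, of order $Z^2$, is due to Hughes \cite{Hu} and to Siedentop and Weikard \cite{SW}, and the term of order $Z^{5/3}$ to Fefferman and Seco \cite{FS}. Ivrii and Sigal \cite{IS} and Ivrii \cite{Iv} treated ions and molecules. Frank, Siedentop, and Warzel \cite{FSW} and Solovej, S\o rensen, and Spitzer \cite{SSS} showed how relativity changes the Scott term.

None of these terms sees the shells on which atomic physics rests. In the shell model, the electrons fill the levels of a central field in the order of their energies (Aufbau principle), and the highest occupied level gives the ionization energy (Koopmans \cite{Ko}). To make mathematical sense of this model is Problem 11 in Simon's list \cite{Si}. Friesecke and Goddard \cite{FG} did so for $N\leq10$ and $Z\to\infty$. For $N$ comparable to $Z$, Bjerg, Fournais, Hearnshaw, and Solovej \cite{BFHS} found the distribution of angular momenta to leading order, and Bjerg and Solovej \cite{BS} proved periodicity in a mean-field model. Ionization energies were bounded by Seco, Sigal, and Solovej \cite{SeSS} and compared with Thomas-Fermi theory by Ivrii \cite{Iv}; see also the recent preprints \cite{OA}. These results for large $N$ do not resolve single subshells of the many-particle ground state.

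The scales show why. Near the Fermi level a typical subshell holds about $Z^{1/3}$ electrons and lies at a distance of about $Z^{2/3}$ from the next one. Filling the wrong subshell therefore costs an energy of order $Z$. The bound of Bach \cite{Ba} and of Graf and Solovej \cite{GS} on the error of Hartree-Fock theory is $O(Z^{5/3-\delta})$, and the true error is expected to be of order $Z\log Z$ (Kunz and Rueedi \cite{KR}). Thus even a sharp bound on the size of this correlation energy would not determine the configuration.

We get around this by a choice of the zero of energy. In \cite{FSW} the relativistic energy is measured from the energy of the Schr\"odinger atom. Here we measure the energy from that of an auxiliary many-particle system, the core, in which the levels next to the Fermi level are frozen. The core carries essentially all of the correlation energy, and we never have to compute it.

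Let $E(N)$ be the ground state energy of
\begin{equation}
H_N:=\sum_{i=1}^N\left(\tfrac12p_i^2-Z|x_i|^{-1}\right)+\sum_{i<k}|x_i-x_k|^{-1}
\quad\text{in}\quad\bigwedge_{i=1}^NL^2(\rz^3)\otimes\cz^q .
\end{equation}
For $N\leq Z$ it is an eigenvalue by Zhislin's theorem. The \emph{central field model} is obtained by minimizing the Hartree-Fock functional
\begin{equation}
\cE_\HF(\gamma):=\tr\left(\tfrac12p^2-Z|x|^{-1}\right)\gamma+\frac12\iint\frac{\rho_\gamma(x)\rho_\gamma(y)-|\gamma(x,y)|^2}{|x-y|}\,\rd x\,\rd y
\end{equation}
over all $0\leq\gamma\leq1$ of trace $N$ that commute with rotations and with all spin matrices. For $N<Z$ a minimizer $\gamma_N$ exists by the usual argument \cite{LS2,So}: the functional is weakly lower semicontinuous on the set where $\tr\gamma\leq N$, and no mass is lost because the Fock operator
\begin{equation}
F_N:=\tfrac12p^2-Z|x|^{-1}+\rho_{\gamma_N}*|x|^{-1}-\gamma_N(x,y)|x-y|^{-1}
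\end{equation}
has infinitely many negative eigenvalues. We write $\mu_N$ and $\mu_N^+$ for its $N$-th and $(N+1)$-st eigenvalue. The Euler-Lagrange equation says
\begin{equation}\label{eq:EL}
\chi_{(-\infty,\mu)}(F_N)\leq\gamma_N\leq\chi_{(-\infty,\mu]}(F_N),\qquad\mu\in[\mu_N,\mu_N^+].
\end{equation}
The joint eigenspaces of $F_N$ and $\gamma_N$ split into \emph{subshells}. Each has one radial function, one angular momentum $l$, and dimension $q(2l+1)$.

\begin{theorem}\label{t1}
Let $q\in\nz$ and $0<\lambda_1<\lambda_2<1$. There is a $\delta>0$ such that the following holds for all large $Z$, for the integers $N\in[\lambda_1Z,\lambda_2Z]$, and for any choice of the minimizers $\gamma_N$.
\begin{enumerate}
\item[(i)] \emph{(Aufbau principle)} For every such $N$, the one-particle density matrix $\gamma_\Psi$ of every ground state $\Psi$ of $H_N$ satisfies
\begin{equation}
\tr\left[\gamma_\Psi\,\chi_{\{F_N>\mu_N+Z^{2/3-\delta}\}}\right]+\tr\left[(1-\gamma_\Psi)\,\chi_{\{F_N<\mu_N-Z^{2/3-\delta}\}}\right]\leq Z^{1/3-\delta}.
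\end{equation}
\item[(ii)] \emph{(Koopmans' formula)} For all but at most $Z^{1-\delta}$ of these $N$,
\begin{equation}
\left|E(N-1)-E(N)+\mu_N\right|\leq Z^{2/3-\delta}.
\end{equation}
\item[(iii)] For every such $N$, every $\mu\in[\mu_N,\mu_N^+]$, and every $N'\in\nz$,
\begin{equation}
E(N')\geq E(N)+\mu(N'-N)-Z^{1-\delta}.
\end{equation}
\end{enumerate}
\end{theorem}

We add some comments.
\begin{enumerate}
\item The band in (i) and the error in (ii) are small compared with the mean spacing of the subshells; see Theorem \ref{t2}(a). The number of misplaced electrons in the whole ion is small compared with the capacity of one typical subshell. In particular, \emph{each} subshell outside the band with $l\gg Z^{1/3-\delta}$ is asymptotically full or empty, as the shell model prescribes. The ionization energy in (ii) is itself of order $Z^{4/3}$.
\item Closed shells of the model are visible in the exact energy, since (iii) gives
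$$E(N+k)+E(N-k)-2E(N)\geq k(\mu_N^+-\mu_N)-2Z^{1-\delta}.$$
For a gap of order $Z^{2/3}$ the first term dominates well before $k$ reaches the size of a subshell.
\item The degree of ionization may be arbitrarily small, but neutral atoms are not covered, and neither is a relativistic kinetic energy. We do not exclude that several subshells lie in the band, and we do not determine the state within them. We do not compute $\delta$.
\item Bounds on pair operators by the excitation energy, as in Lemma \ref{l:one}, go back to Hainzl, Porta, and Rexze \cite{HPR} and are central to the work on the random phase approximation \cite{BNPSS,CHN}. Lemma \ref{l:orbits} is a weak analogue for ions of the aperiodicity theorem in \cite{FS2}.
\end{enumerate}

Spin only multiplies dimensions by $q$ and adds a summation to each density, so we take $q=1$ from now on. Section \ref{s2} contains the one-particle estimates, and Section \ref{s3} the many-particle argument.

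\section{Bounds on the Central Field Spectrum}\label{s2}

We set $h:=Z^{-1/3}$ and $\lambda:=N/Z$, and we measure lengths in units of $h/2$ and energies in units of $2Z^{4/3}$. The kinetic energy becomes $h^2p^2$, the nuclear potential $-1/r$ with $r=|x|$, and the interaction $w(x,y):=h^3|x-y|^{-1}$. We write $w\rho$ for the potential of $\rho$, $D(\rho):=\frac12(\rho,w\rho)$, and $w_y$ for multiplication by $w(\cdot,y)$. For an operator $A$ we put
$$\rho_A(x):=A(x,x),\quad A_y:=A(\cdot,y)\in L^2,\quad K_A(x,y):=w(x,y)A(x,y),$$
and $\Ex(A):=\iint w\,|A(x,y)|^2$. The trace and Hilbert-Schmidt norms are $\|A\|_1$ and $\|A\|_2$.

Throughout, $h$ is small and all constants are uniform for $\lambda$ in a compact subset of $(0,1)$. We write
$$A\lesssim B\quad\text{if for every $\epsilon>0$ one has }A\leq C_\epsilon h^{-\epsilon}B .$$
Logarithmic factors are thus absorbed without mention.

Fix $N$ and $\mu\in[\mu_N,\mu_N^+]$, and abbreviate $\gamma:=\gamma_N$, $K:=K_\gamma$, $\Phi:=1/r-w\rho_\gamma$,
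$$F:=h^2p^2-\Phi-K,\qquad e:=F-\mu,\qquad\nu=\nu_l:=h(l+\tfrac12).$$
Since $\cE_\HF(\gamma)\leq0$, the Lieb-Thirring inequality and Newton's theorem give
\begin{equation}\label{eq:basic}
\tr h^2p^2\gamma\leq Ch^{-3},\quad0\leq K\leq w\rho_\gamma\leq C,\quad\frac{1-\lambda}r\leq\Phi\leq\frac1r,\quad0\leq-\Phi'\leq\frac1{r^2}.
\end{equation}
So $F$ lies between two hydrogen operators, and $-C\leq\mu\leq-3\Lambda$ for a small constant $\Lambda>0$. The main result of this section describes the subshells near $\mu$.

\begin{theorem}\label{t2}
There is a $\delta_0\in(0,\frac1{100})$ such that, with $t_*:=h^{1+\delta_0}$, the following holds.
\begin{enumerate}
\item[(a)] Let $t_*\leq s\leq2\Lambda$. The subshells with $|e|\leq s$ have $l\leq C/h$. Their number is $\lesssim1+s/h$ for each $l$, and $\lesssim sh^{-2}$ in total.
\item[(b)] There are subshells with $l\geq h^{-1/2}$ both in $-t_*\leq e<0$ and in $0<e\leq t_*$.
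\item[(c)] Let $t_*\leq s\leq s'\leq h$ and $1\leq J\leq h^{-1/6}$. Consider the subshells with $|e|\leq s$ for which another subshell has $|e|\leq s'$ and an angular momentum differing by at most $J$. Their number is $\lesssim J^2(s'/h)^{\delta_0}sh^{-2}$.
\item[(d)] For $t_*\leq s\leq h$ one has $\Ex(\chi_{[-s,s]}(e))\lesssim s$.
\end{enumerate}
\end{theorem}

\subsection{Reminder on Thomas-Fermi Theory}

Let $\rho_\TF$ be the Thomas-Fermi density of mass $N$, let $\Phi_\TF:=1/r-w\rho_\TF$, and let $\mu_\TF<0$ be the chemical potential. Then $\Phi_\TF+\mu_\TF=\chi(r)/r$, where $\chi''=c_0r^{-1/2}\chi_+^{3/2}$ with $c_0>0$ and $\chi(0)=1$. The function $\chi$ has a single, simple zero $R_0$, is analytic in $\sqrt r$ on $[0,R_0)$, and depends continuously on $\lambda$ \cite{LS,Hi}.

We use one result of semiclassical analysis. Ivrii \cite[(25.1.27) and Section 25.4]{Iv} proved that the Coulomb energy of $\rho_\Psi-\rho_\TF$ is $O(Z^{5/3})$ for ground states $\Psi$ with $N\asymp Z$. In our units,
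\begin{equation}\label{eq:ivrii}
D(\rho_\Psi-\rho_\TF)\leq Ch^{-1}.
\end{equation}

\begin{proposition}\label{p:tf}
One has $\|\nabla(\Phi-\Phi_\TF)\|_{L^2}\leq Ch$ and hence $|\Phi-\Phi_\TF|\leq Chr^{-1/2}$.
\end{proposition}

\begin{proof}
Let $\mathcal R$ be $\cE_\HF$ without the exchange term. By convexity its infimum at trace $N$ is not changed by imposing rotation invariance, so $\cE_\HF(\gamma)\leq\inf\mathcal R$. Also $E(N)\leq\inf\mathcal R$ by Lieb's variational principle \cite{Li}. The Lieb-Oxford \cite{LO} and Lieb-Thirring inequalities now show that $\mathcal R(\gamma)$ and $\mathcal R(\gamma_\Psi)$ are at most $\inf\mathcal R+Ch^{-1}$. Evaluating $\mathcal R$ at their midpoint gives $D(\rho_\gamma-\rho_\Psi)\leq Ch^{-1}$. Combine this with \eqref{eq:ivrii}. The pointwise bound follows since the potentials are radial.
\end{proof}

In the variable $\xi=\log r$ we define
$$U_E:=r^2(\Phi_\TF+E),\qquad S(\nu,E):=\frac1\pi\int(U_E-\nu^2)_+^{1/2}\rd\xi,\qquad\Omega(\nu):=\partial_\nu S(\nu,\mu_\TF),$$
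and $\nu_*^2:=\max U_{\mu_\TF}$.

\begin{lemma}\label{l:orbits}
If $\Lambda$ is small and $|E-\mu_\TF|\leq3\Lambda$, then $U_E$ has only one critical point in $\{U_E\geq0\}$, a non-degenerate maximum. Consequently $S$ is Lipschitz, and $\partial_ES\asymp1$ where $S>0$. Moreover, $\Omega\in C^1[0,\nu_*]$, and there is a $c_1>0$ with
\begin{equation}\label{eq:level}
\left|\{\nu\in[0,\nu_*]:|\Omega(\nu)-z|\leq\epsilon\}\right|\leq C\epsilon^{c_1}\qquad\text{for all }z\in\rz,\ \epsilon>0 .
\end{equation}
\end{lemma}

\begin{proof}
Where it is positive, $U:=U_{\mu_\TF}=r\chi$ solves $\ddot U=3\dot U+U(c_0r\sqrt U-2)$. If $\ddot U\geq0$ at a critical point, then $U$ increases from there on, contradicting $\chi(R_0)=0$. This proves the first claim for $E=\mu_\TF$, and the claim is stable under small changes of $E$.

We have $-\pi\Omega=\nu\int(U-\nu^2)_+^{-1/2}\rd\xi$, which is analytic on $(0,\nu_*]$. For small $r$ we can write $\rd\xi=(1/U+f(\sqrt U))\,\rd U$ with $f$ analytic. The region of small $r$ where $U\leq U_1$ thus contributes
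$$2\arccos(\nu/\sqrt{U_1})+2\nu\int_0^{\sqrt{U_1-\nu^2}}f\big(\sqrt{\nu^2+y^2}\big)\,\rd y,$$
and the rest contributes $\nu$ times a $C^1$ function of $\nu^2$. Hence $\Omega$ is $C^1$ up to $0$. We subtract the same expressions for the Kepler problem $\chi_0=1-r/R_0$, for which $\Omega\equiv-1$, and find
$$-\pi\Omega'(0)=\int_0^{R_0}r^{-3/2}\big(\chi^{-1/2}-\chi_0^{-1/2}\big)\,\rd r .$$
This is positive since $\chi$ is strictly convex. So at each point of $[0,\nu_*]$ some derivative of $\Omega$ of positive order does not vanish. Van der Corput's sublevel set estimate and compactness in $(\nu,\lambda)$ yield \eqref{eq:level}.
\end{proof}

\subsection{Pointwise Bounds}

Let $\omega(x):=1+(r+h^2)^{-1}$. We shall use that, for $0\leq b<3$, each of $\omega^b$ and $r^{-b}$ dominates its own Hardy-Littlewood maximal function up to a constant.

\begin{lemma}\label{l:dens}
The density of $\chi_{(-\infty,0)}(F)$ is at most $Ch^{-3}\omega^{3/2}$. For $0\leq A\leq1$ and $\|u\|=1$,
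\begin{equation}\label{eq:K}
\|K_Au\|\leq Ch^3\Big(\int\rho_A|u|^2\Big)^{1/3}.
\end{equation}
In particular, $\|K\|\leq Ch$ and $K\leq Ch^{5/3}\omega$.
\end{lemma}

\begin{proof}
Unit vectors in the range of $\chi_{(-\infty,0)}(F)$ satisfy $\|p^2u\|\leq Ch^{-4}$, hence $|u|^2\leq Ch^{-6}$. This settles points $|y|\leq h^2$. For $|y|\geq h^2$ we write the equation $F\phi_i=\varepsilon_i\phi_i$ as $(h^2p^2+E_i)\phi_i=(\omega(y)+\Phi+K)\phi_i$ with $E_i=\omega(y)-\varepsilon_i\geq\omega(y)$. The kernel of $(h^2p^2+E)^{-1}$ is $\int_E^\infty g_s(x)\,\rd s$, where $g_s(x)=e^{-\sqrt s|x-y|/h}/(8\pi h^3\sqrt s)$. By the inequalities of Minkowski and Bessel,
$$\Big(\sum_i|\phi_i(y)|^2\Big)^{1/2}\leq\int_{\omega(y)}^\infty\|(\omega(y)+\Phi+K)g_s\|\,\rd s\leq C\omega(y)\int_{\omega(y)}^\infty h^{-3/2}s^{-5/4}\rd s,$$
which is the first claim. Next, $K_A=h^3\int(2\pi^2k^2)^{-1}e^{ikx}Ae^{-ikx}\rd k$ and $\int\|Ae^{-ikx}u\|^2\rd k\leq C\int\rho_A|u|^2$. Splitting at $|k|=R$ gives $\|K_Au\|\leq Ch^3\big(R+R^{-1/2}(\int\rho_A|u|^2)^{1/2}\big)$, and we optimize in $R$.
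\end{proof}

\begin{lemma}\label{l:quasi}
Let $u$ be a unit vector in the range of $\chi_{(-\infty,0)}(F)$ with $\|(F-E)u\|\leq s$, where $-C\leq E\leq0$ and $h\leq s\leq h^{-2}$. Then
$$\int r^{-3/2}|u|^2+\|hpu\|^2\lesssim s/h,\qquad|u(y)|^2\lesssim sh^{-3}\omega(y)^{1/2}.$$
\end{lemma}

\begin{proof}
The function $f:=(h^2p^2-\Phi-E)u$ has norm at most $Cs$. We use
\begin{equation}\label{eq:cacc}
\int\eta|h\nabla u|^2=\int\big(\eta(\Phi+E)+\tfrac12h^2\Delta\eta\big)|u|^2+\Re\int\eta\overline uf
\end{equation}
and Morawetz's identity \cite{Mo}
\begin{equation}\label{eq:mor}
\int\Big(4h^2\nabla\overline u\cdot(\nabla^2\varphi)\nabla u+(2\nabla\varphi\cdot\nabla\Phi-h^2\Delta^2\varphi)|u|^2\Big)=2\Re\int\overline f(2\nabla\varphi\cdot\nabla u+u\Delta\varphi).
\end{equation}

Let $\frac12<b<1$, $R:=(1+s)^{-1}$, and $Y:=\int_{r<2R}r^{b-2}|u|^2$. Take $\varphi$ radial with $\varphi'=r^b$ for $r\leq R$ and $\varphi'=0$ for $r\geq2R$. Terms supported in $R\leq r\leq2R$ on the left of \eqref{eq:mor} are $O(R^{b-2})$ by \eqref{eq:cacc}. For $r\leq R$ we have $\nabla^2\varphi\geq br^{b-1}$, and we insert \eqref{eq:cacc} with $\eta=\varphi'/r$. The terms $h^2r^{b-3}|u|^2$ then have the total coefficient $b(1-b)(2-b)>0$, and by \eqref{eq:basic} the potential terms give at least $((4b-2)r^{b-2}-Cr^{b-1})|u|^2$. Finally, $\|\varphi'h\nabla u\|^2\leq C+Ch^2R^bY$ by \eqref{eq:cacc}. Altogether
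$$Y\leq C_b\big(s/h+sR^{b/2}Y^{1/2}+R^{b-2}\big),$$
so $Y\leq C_bs/h$. Since $b$ may be close to $\frac12$ and $|u|^2\leq Ch^{-6}$, the bound on $\int r^{-3/2}|u|^2$ follows. The bound on $\|hpu\|$ follows from \eqref{eq:cacc} with $\eta=1$.

For the pointwise bound we may assume $s\leq\omega(y)$, by Lemma \ref{l:dens}. If $|y|\geq h^2$, take the convex function $\varphi=|x-y|+x\cdot y/|y|$. It satisfies $-\Delta^2\varphi=8\pi\delta_y$ and $|\nabla\varphi|\leq C\eta$ with $\eta:=\min\{1,r/|y|\}$. Thus
$$h^2|u(y)|^2\leq C|y|^{-1/2}\int r^{-3/2}|u|^2+Cs\big(\|\eta\nabla u\|+\||x-y|^{-1}u\|\big).$$
The last bracket is at most $C\omega(y)^{1/2}/h$ by \eqref{eq:cacc} and Hardy's inequality. If $|y|\leq h^2$, the local elliptic estimate on the scale $h^2$ gives $|u(y)|^2\leq Ch^{-6}(\int_{r<2h^2}|u|^2+h^4s^2)\lesssim sh^{-4}$.
\end{proof}

\begin{lemma}\label{l:eig}
There is a constant $R_1$ such that every normalized $\phi$ in a subshell with $|e|\leq2\Lambda$ satisfies
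$$\int r^{-3/2}|\phi|^2+\|hp\phi\|^2\lesssim1,\qquad\int r^{-2}|\phi|^2\lesssim\nu^{-1},\qquad\int_{r>R_1}|\phi|^2\lesssim h^2 .$$
\end{lemma}

\begin{proof}
The first bound is Lemma \ref{l:quasi} with $s=h$ and $E$ the eigenvalue. It gives $\|K\phi\|\lesssim h^2$ by \eqref{eq:K}. Since $E\leq-\Lambda$, we have $\nu\leq C$. For a radial cut-off $\eta$, Hardy's inequality at angular momentum $l$ yields
$$\int\eta^2\big(\nu^2r^{-2}-r^{-1}+\Lambda\big)|\phi|^2\leq h^2\int|\nabla\eta|^2|\phi|^2+\|K\phi\| .$$
Taking $\eta$ supported in $r\geq2/\Lambda$ gives the last bound. Taking $\eta=1$ for $r\leq\nu^2/4$ and $\eta=0$ for $r\geq\nu^2/2$ reduces the second bound to the region $r\geq\nu^2/4$, where $r^{-2}\leq2\nu^{-1}r^{-3/2}$.
\end{proof}

\subsection{Counting Subshells}

\begin{proof}[Proof of Theorem \ref{t2}]
Let $n_l(E)$ be the number of subshells with angular momentum $l$ and eigenvalue at most $E$.

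\emph{Step 1: a coarse count.} For $h^2p^2-\Phi_\TF$ in place of $F$, this is the number of non-positive eigenvalues of $-h^2\partial_\xi^2+\nu^2-U_E$ in $L^2(\rz)$. Up to $O(1)$ it is the number of zeros of a real solution $v$ in the interval $\{U_E>\nu^2\}$, whose length is $O(|\log h|)$. With $k:=(U_E-\nu^2)^{1/2}+h$, the derivative of the Pr\"ufer angle $\arctan(kv/h\dot v)$ differs from $(U_E-\nu^2)^{1/2}/h$ by at most $1+|\dot k|/k$. By Lemma \ref{l:orbits} the count is therefore $S/h+O(|\log h|)$. By Proposition \ref{p:tf} and Lemma \ref{l:dens}, $F$ lies between the operators $h^2p^2-(1\pm Ch)\Phi_\TF\mp Ch$. Dividing these by $1\pm Ch$, we get
\begin{equation}\label{eq:coarse}
n_l(E)=S(\nu,E)/h+O(|\log h|),\qquad|E-\mu_\TF|\leq\tfrac52\Lambda .
\end{equation}
Since $\int2\nu S(\nu,\mu_\TF)\,\rd\nu=\lambda$, summation over $l$ shows $|\mu-\mu_\TF|\lesssim h$. Then \eqref{eq:coarse} gives the bound for each $l$ in (a), and the total bound when $s\geq h/C$.

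\emph{Step 2: a fine count.} Put $d:=h^{2\delta_0}$ and call $l$ regular if $d\leq\nu\leq\nu_*-d$. Let $\tilde\Phi$ arise from $\Phi$ by mollifying $\Phi-\Phi_\TF$ in $\xi$ on the scale $h^{1/10}$. By Proposition \ref{p:tf} and Lemma \ref{l:dens}, $F$ lies between the operators $h^2p^2-\tilde\Phi\mp Ch^{21/20}(1+1/r)$. For $|E-\mu|\leq h$ the corresponding functions $U$ differ from $U_{\mu_\TF}$ by $O(h^{7/10})$ in $C^3(\{r\leq C\})$. So for regular $l$ the function $U-\nu^2$ has exactly two zeros $\xi_\pm$, with slopes at least $d^2/C$ in modulus.

Let $S_U$ be its action. The Liouville transformation $z(\xi)$ defined by
$$(2S_U-z^2)\dot z^2=U-\nu^2,\qquad z(\xi_\pm)=\pm\sqrt{2S_U},$$
has three derivatives on $[\xi_--1,\xi_++1]$, and these and $1/\dot z$ are bounded by $d^{-C}$. The substitution $v=\dot z^{-1/2}g(z)$ turns the quadratic form into $\int h^2|g'|^2+(z^2-2S_U+O(h^2d^{-C}))|g|^2$. Localizing either problem to this interval costs $O(h^2d^{-C})$ by the IMS formula, and the exterior parts are positive. Comparison with the harmonic oscillator gives the count $\lfloor S_U/h+\frac12+O(hd^{-C})\rfloor$.

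Let $\tilde S$ be the action of $\tilde\Phi$, and let $\varphi_l:=\tilde S(\nu_l,\mu)/h+\frac12$. For small $\delta_0$, the first derivatives of $\tilde S$ differ from those of $S$ at $(\nu,\mu_\TF)$ by $O(h^{1/2})$. Hence, for regular angular momenta,
\begin{align}
n_l(\mu+E)&=\big\lfloor\varphi_l+\tau E/h+O(h^{1/25})\big\rfloor,&&|E|\leq h,\quad\tau=\tau(l,E)\asymp1,\label{eq:fine}\\
\varphi_{l+j}-\varphi_l&=j\,\Omega(\nu_l)+O(h^{1/3}),&&|j|\leq L:=\lceil h^{-1/6}\rceil .\label{eq:phase}
\end{align}

\emph{Step 3: equidistribution.} Divide the regular $l$ into blocks of length $L$, discarding at least $L$ and at most $2L$ values at either end. By Dirichlet's theorem, the value of $\Omega$ at the beginning of a block is within $1/(kL)$ of a reduced fraction with denominator $k\leq L$. Discard the blocks with $k\leq1/d$. By \eqref{eq:level} they form a fraction $O(d^{-2}L^{-c_1})$, which is $O(d)$ if $\delta_0\leq c_1/36$. By Step 1, all irregular or discarded $l$ together carry $\lesssim d/h$ subshells with $|e|\leq h$. This is admissible in (a) and (c).

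In a remaining block, any $k$ consecutive $\varphi_l$ lie, modulo $1$, within $O(h^{1/6})$ of the $k$ points of a translate of $k^{-1}\gz/\gz$. So every arc of length $\sigma\geq Cd$ contains $\asymp\sigma L$ of the phases. By \eqref{eq:fine}, a subshell with $|e|\leq s$ requires $\dist(\varphi_l,\gz)\leq Cs/h$. This completes (a). Phases in the arcs $\pm[ct_*/h,2ct_*/h]$, with $c$ small, produce the subshells in (b).

In (c) we may assume that $s'/h$ is small. Then \eqref{eq:fine} allows only one subshell with $|e|\leq s'$ for each $l$. By \eqref{eq:phase}, a second subshell forces $\dist(j\Omega(\nu_l),\gz)\leq Cs'/h$ for some $1\leq j\leq J$. By \eqref{eq:level} this happens only in a fraction $O(J^2(s'/h)^{c_1})$ of the blocks, and each block contains $O(Ls/h)$ subshells with $|e|\leq s$.

\emph{Step 4: the exchange energy.} Let $P:=\chi_{[-s,s]}(e)$, and let $f_i$ be the radial functions of its subshells, with $\int r^2|f_i|^2\rd r=1$. The functions $rf_i$ solve the radial equations of $h^2p^2-\Phi-\mu$ up to $O(h)$ in $L^2(\rz_+)$. Therefore
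$$|\nu_i^2-\nu_k^2|\,\Big|\int\overline{f_i}f_k\,\rd r\Big|\leq Ch .$$
Together with Lemma \ref{l:eig}, the Gram matrix of the $\sqrt{\nu_i}f_i$ in $L^2(\rd r)$ has entries $\lesssim(1+|l_i-l_k|)^{-1}$. By (a) its norm is $\lesssim1$. Write $r'=|y|$, let $\vartheta$ be the angle between $x$ and $y$, and let $\mathsf P_l$ be the Legendre polynomials. The addition theorem gives
$$\int|P(x,y)|^2\rd r\lesssim h^{-1}\sum_i(2l_i+1)\mathsf P_{l_i}(\cos\vartheta)^2|f_i(r')|^2 .$$
For $r\leq r'$ we have $|x-y|\geq r\sin\vartheta$. Also $(2l+1)\mathsf P_l^2\leq C\min\{l+1,1/\sin\vartheta\}$. So the region $\min\{r,r'\}\leq R_1$ contributes $\lesssim h^2\sum_i1\lesssim s$ to $\Ex(P)$. By the Schwarz and Hardy inequalities and Lemma \ref{l:eig}, the rest is at most $2h^3(\int_{r>R_1}\rho_P)^{1/2}(\tr p^2P)^{1/2}\lesssim h^3\tr P\lesssim s$.
\end{proof}

\subsection{Density of States and Fluctuations}

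Set $\beta:=\delta_0/4$, $t:=h^{1+2\beta}$, and $t_j:=2^jt$, and choose $j_*$ with $t_{j_*}\in(\Lambda,2\Lambda]$. Let
$$\Pi_j:=\chi_{[-t_j,t_j]}(e)\quad(0\leq j\leq j_*),\qquad\Pi_{j_*+1}=\Pi_{j_*+2}=\Pi:=\chi_{(-\infty,t_{j_*}]}(e).$$
We call $P_0:=\Pi_0$ the \emph{window}. Further, let $P_j:=\Pi_j-\Pi_{j-1}$ for $1\leq j\leq j_*+1$, and
$$P_{j_*+2}=P_>:=1-\Pi,\qquad P_\pm:=\chi_{\{\pm e>t\}},\qquad P_\perp:=1-P_0 .$$
For $j\geq1$ we have $|e|\geq t_j/4$ on $P_j$. The radial function
$$m:=\sum_{j=0}^{j_*+2}t_j^{-1}\rho_{\Pi_j}$$
serves as a local density of states. We also need $v(x,y):=w(x,y)e^{-\kappa|x-y|}$ with $\kappa\geq0$.

\begin{lemma}\label{l:m}
One has $\tr h^2p^2\Pi_j\lesssim t_jh^{-3}$ and
$$\int m(1+r^{-3/2})\lesssim h^{-3},\qquad\int mw_x^2\lesssim\min\{h^3\omega(x),h^{2-2\beta}\},\qquad\|vm\|_\infty\lesssim\kappa^{-1/2}.$$
\end{lemma}

\begin{proof}
For $j\leq j_*$ the first two bounds follow from Theorem \ref{t2}(a) and Lemma \ref{l:eig}. For $\Pi$ use in addition \eqref{eq:basic} and Lemma \ref{l:dens}. Lemmas \ref{l:dens} and \ref{l:quasi} give $m\lesssim h^{-3-2\beta}\omega^{3/2}$, hence $\int mw_x^2\lesssim h^{2-2\beta}$. They also show that the region $|x-y|\leq h^{10}$ is negligible in this integral. Outside it, the mean of $|x-y|^{-2}$ over $|y|=r'$ is at most $(2rr')^{-1}\log_+\big((r+r')/\max\{h^{10},|r-r'|\}\big)$. This gives the bound $h^3\omega(x)$. Finally, $v\leq h^3\kappa^{-1/2}|x-y|^{-3/2}$, and the mean of $|x-y|^{-3/2}$ over $|y|=r'$ is at most $Cr'^{-3/2}$.
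\end{proof}

\begin{lemma}\label{l:vac}
Uniformly in $k\in\rz^3$ and $\kappa\geq0$,
$$\|P_+e^{ikx}P_-\|_2^2\lesssim h^{-2}\min\{1+|k|,h^{-1}\},\qquad\int m(y)\|P_+v_yP_-\|_2^2\,\rd y\lesssim h .$$
\end{lemma}

\begin{proof}
For an eigenfunction $\phi_i$ with $e_i<0$ and a smooth function $g$,
\begin{equation}\label{eq:comm}
\|P_+g\phi_i\|\leq\min\big\{\|g\phi_i\|,\ |e_i|^{-1}\|[F,g]\phi_i\|\big\}.
\end{equation}
For $g=e^{ikx}$ and $|k|\leq1/h$ the commutator is bounded by $Ch(1+|k|)(1+\|hp\phi_i\|)$. Summing with Theorem \ref{t2}(a), Lemma \ref{l:eig}, and \eqref{eq:basic} proves the first claim. For larger $k$ it is trivial.

Split $v_y$ smoothly into a part supported in $|x-y|\leq2h$, parts supported in $|x-y|\asymp\ell$ with dyadic $\ell\in[h,1]$, and a part supported in $|x-y|\geq1$. By Lemma \ref{l:dens} the first contributes $Ch^4\omega(y)^{3/2}$ to $\|P_+v_yP_-\|_2^2$. The last contributes $\lesssim h^4$, by the argument just given.

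Let $g$ be a dyadic part and $s_0:=h/\ell$. By Lemma \ref{l:quasi}, the $\phi_i$ with $-s\leq e_i<0$ have total density $\lesssim sh^{-3}\omega^{1/2}$ when $s\geq h$. So those with $|e_i|\leq s_0$ contribute $\lesssim h^4\omega(y)^{1/2}$. For the others, \eqref{eq:cacc} and $\|K\|\leq Ch$ give
$$\|[F,g]\phi_i\|^2\leq Ch^6\ell^{-2}\int_{|x-y|\leq C\ell}\big(s_0^2(1+r^{-1})|\phi_i|^2+|K\phi_i|^2\big).$$
We insert this in \eqref{eq:comm} and sum dyadically in $|e_i|\geq s_0$. The first term yields $\lesssim h^4\omega(y)^{3/2}$. In the second term we integrate against $m$ first. By Newton's theorem, $m$ has mass $\lesssim\ell h^{-3}$ in any ball of radius $C\ell$. As $\sum e_i^{-2}\lesssim h^{-3}/s_0$, the result is $\lesssim h^6\ell^{-2}\cdot\ell h^{-3}\cdot h^2\cdot h^{-3}/s_0=h$. The lemma follows since $\int m\omega^{3/2}\lesssim h^{-3}$.
\end{proof}

\section{Proof of the Main Results: Removal of the Correlation Energy}\label{s3}

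We work in Fock space, on normalized vectors $\psi$ with finitely many particles and finite kinetic energy, and write $\langle\cdot\rangle$ for expectations in $\psi$. Let $X(\xi):=\rd\Gamma(\xi)-\tr\xi\gamma$. Colons denote Wick ordering with respect to the quasi-free state with density matrix $\gamma$. For instance,
\begin{equation}\label{eq:wick}
\wick{X(\xi)X(\xi')}=X(\xi)X(\xi')-X\big(\xi(1-\gamma)\xi'-\xi'\gamma\xi\big)-\tr\gamma\xi(1-\gamma)\xi' .
\end{equation}

Let $\Pi':=\Pi_{j'}$, where $t':=t_{j'}\in[h^{1+\beta},2h^{1+\beta})$. We split $X(g)$, for real functions $g$, into five parts:
\begin{gather*}
\sigma_0(g):=X(P_0gP_0),\qquad\sigma_1(g):=X\big(P_0g(\Pi'-P_0)+\mathrm{h.c.}\big),\\
\sigma_2(g):=X\big(P_0g(1-\Pi')+\mathrm{h.c.}\big),\\
n_>(g):=X(P_>gP_>),\qquad n(g):=X(P_\perp gP_\perp)-n_>(g).
\end{gather*}
We regard them as operator-valued charge densities, $n(g)=\int g(y)n(y)\,\rd y$, and put $\sigma:=\sigma_0+\sigma_1$. By \eqref{eq:EL}, $T_0:=X(eP_0)$ and $T:=X(eP_\perp)$ are non-negative. Wick's theorem gives
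\begin{equation}\label{eq:H}
\bigoplus_{N'}\big(H_{N'}-\mu(N'-N)\big)=\cE_\HF(\gamma)+T_0+T+\wick{D(\sigma+\sigma_2+n+n_>)} .
\end{equation}
The \emph{core} consists of the terms that do not involve the window:
$$H_\perp:=T+\wick{D(n+n_>)},\qquad E_\perp:=\inf H_\perp,\qquad B:=H_\perp-E_\perp .$$
We shall see that $E_\perp$ is finite. Our zero of energy is $\cE_\HF(\gamma)+E_\perp$; that is, we compare
$$\cH:=\bigoplus_{N'}\big(H_{N'}-\mu(N'-N)\big)-\cE_\HF(\gamma)-E_\perp\qquad\text{with}\qquad\cG:=B+T_0+D(\sigma).$$
The three terms of $\cG$ are non-negative. Set $\theta:=\delta_0\beta/8$ and $\zeta:=h^{1+\theta/3}$.

\begin{proposition}\label{p:main}
One has $-\zeta\leq\cH\leq3\cG+\zeta$ and $\cG\lesssim\cH+\zeta$.
\end{proposition}

In the original units $\zeta$ is of order $Z^{1-\theta/9}$. We prove the proposition in the next three subsections and then deduce Theorem \ref{t1}.

\subsection{Estimates in Fock Space}

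Put $c(f):=a(f)$ for $f$ in the range of $P_+$, and $c(f):=a^*(f)$ for $f$ in the range of $P_-$. A \emph{block} of order $j\geq1$ is one of the projections $P_jP_\pm$; the block of order $0$ is $P_0$. There are $O(|\log h|)$ blocks. For a block $P$ of order $j\geq1$ with orthonormal basis $\phi_i$,
\begin{equation}\label{eq:number}
\sum_i\|c(\phi_i)\psi\|^2=\int\|c(P_y)\psi\|^2\rd y\leq4\langle T\rangle/t_j .
\end{equation}
The total number $\cN$ of these excitations satisfies $\cN\leq T/t$.

\begin{lemma}\label{l:one}
Let $\xi$ be symmetric with $P_0\xi P_0=0$. Then
\begin{equation}\label{eq:HS}
\|X(\xi)\psi\|^2\lesssim\|\xi\|_2^2\,(1+\langle T\rangle/t).
\end{equation}
If also $P_>\xi P_>=0$, then for every $0\leq j_0\leq j_*$
\begin{align}
|\langle X(\xi)\rangle|^2&\lesssim\langle T\rangle\sum_jt_j^{-1}\|\xi\Pi_j\|_2^2,\label{eq:mean}\\
\|X(\xi)\psi\|^2&\lesssim\langle T\rangle\Big(\sum_{j\leq j_0}\frac{\|\Pi_j\xi\Pi_j\|_2^2}{t_j}+\sum_{j>j_0}\frac{\|\xi\Pi_j\|_2^2}{t_j}\Big)+\|P_+\xi P_-\|_2^2+\|\xi\Pi_{j_0}\|_2^2 .\label{eq:var}
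\end{align}
In particular, $|\langle n(g)\rangle|^2\lesssim\langle T\rangle\int mg^2$.
\end{lemma}

\begin{proof}
Let $P,P'$ be blocks of orders $j\geq k$ with $j\geq1$, and let $\eta:=P\xi P'$. One of $X(\eta)$ and $X(\eta^*)$ has the form $Y=\sum_ia^\#(f_i)c(\phi_i)$, where $\phi_i$ is a basis of $P$, $a^\#$ is $a$ or $a^*$, and $\sum\|f_i\|^2=\|\eta\|_2^2$. So $\|Y\psi\|^2\leq4\|\eta\|_2^2\langle T\rangle/t_j$, which gives \eqref{eq:mean}. Since $\|[Y,Y^*]\|\leq2\|\eta\|_2^2$, we also have $\|Y^*\psi\|^2\leq\|Y\psi\|^2+2\|\eta\|_2^2$. This gives \eqref{eq:HS}. It suffices for \eqref{eq:var} if $k\leq j_0$ or if the blocks have opposite signs. In the remaining case $Y^*$ has the same form as $Y$ with $P'$ in place of $P$, so $\|Y^*\psi\|^2\leq4\|\xi\Pi_k\|_2^2\langle T\rangle/t_k$.
\end{proof}

The next lemma handles all quartic terms. Of the two fields at one point, we bound the one farther from the Fermi level by $T$ and the other by the Pauli principle.

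\begin{lemma}\label{l:two}
For a family of symmetric operators $\xi_y$ with $\Xi:=\int m(y)\|X(\xi_y)\psi\|^2\rd y$,
\begin{align}
\Big|\int\langle\wick{n(y)X(\xi_y)}\rangle\rd y\Big|^2&\lesssim\langle T\rangle\Big(\Xi+\sup_{j,A}\frac1{t_j}\int\|\xi_yA_y\|^2\rd y\Big),\label{eq:v1}\\
\Big|\int\langle\wick{\sigma_2(y)X(\xi_y)}\rangle\rd y\Big|^2&\lesssim\langle T\rangle\Big(h^\beta\Xi+\sup_{0\leq A\leq P_0}\frac1{t'}\int\|\xi_yA_y\|^2\rd y\Big),\label{eq:v2}\\
\Big|\int\langle\wick{n_>(y)X(\xi_y)}\rangle\rd y\Big|&\leq C\langle T\rangle\sup_y\|\xi_y\|_1 .\label{eq:v3}
\end{align}
In \eqref{eq:v1}, $A$ runs through the blocks with $A\leq\Pi_j-P_0$.
\end{lemma}

\begin{proof}
The density $n(y)$ is a sum of terms $\pm c(P_y)^*a^\#(A_y)$ and their adjoints, where $P$ is a block of order $j$ and $A\leq\Pi_j-P_0$. The factor $c^*$ can be moved out of the Wick product to the left. Moreover, $\wick{a^\#(f)X(\xi)}$ differs from $a^\#(f)X(\xi)$ by a single field operator of norm $\|\xi\gamma f\|$ or $\|\xi(1-\gamma)f\|$. Now use $\|a^\#(A_y)\|^2=\rho_A(y)\leq t_jm(y)$, the Schwarz inequality, and \eqref{eq:number}. For $\sigma_2$ the second block is $P_0$ and $t_j\geq t'$, so $\rho_{P_0}/t_j\leq h^\beta m$. For \eqref{eq:v3} write the Wick product as $a_y^{>*}X(\xi_y)a_y^>$, with $a^>_y:=a((P_>)_y)$, and use $\|X(\xi)\|\leq\|\xi\|_1$.
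\end{proof}

We call the suprema in \eqref{eq:v1} and \eqref{eq:v2} the contraction terms. The first is at most $\int m\|\xi_y\|^2\rd y$. Moreover, by Hardy's inequality and Lemma \ref{l:m},
\begin{equation}\label{eq:hardy}
\int\|w_yA_y\|^2\rd y\leq4h^6\tr p^2\Pi_j\lesssim ht_j,\qquad0\leq A\leq\Pi_j .
\end{equation}

\subsection{Stability of the Core}

\begin{lemma}\label{l:core}
Let $\tau$ be a real charge density whose potential $\varphi=w\tau$ satisfies $\|\varphi\|_\infty\leq h^{1/10}$. Then for every $\epsilon>0$ and small $h$,
$$H_\perp+n(\varphi)+D(\tau)\geq\tfrac12T-h^{1-\epsilon}.$$
In particular, $0\leq-E_\perp\lesssim h$ and $T\lesssim B+h$.
\end{lemma}

\begin{proof}
Split $w=v+v'$ with $\kappa=h^{-\epsilon/3}$. Both kernels are positive definite, and $v'$ is $w$ convolved with a probability measure.

For $v'$ we use the Fourier representation and \eqref{eq:wick}. The part of $\wick{D(n+n_>)}$ belonging to $v'$ equals $\frac12(n+n_>,v'(n+n_>))$ minus a constant and minus a term $X(\xi)$ with $\xi=P_\perp\xi P_\perp$ and $\|\xi\|\leq h^3\kappa$. The constant is $\lesssim h\kappa^2$ by Lemma \ref{l:vac}. Also
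$$|\langle X(\xi)\rangle|\leq\|\xi\|\big(\langle\cN\rangle+2N^{1/2}\langle\cN\rangle^{1/2}\big)\leq o(1)\langle T\rangle+h .$$
We complete the square with $\tau$ and drop it. Of $n(\varphi)+D(\tau)$ there remains
$$n(v\tau)+\tfrac12(\tau,v\tau)-n_>(v'\tau).$$
The last term is $O(\|\varphi\|_\infty T)$. By Schur's test and Lemma \ref{l:m},
\begin{equation}\label{eq:schur}
\int m|v\tau|^2\leq\|vm\|_\infty(\tau,v\tau)\lesssim\kappa^{-1/2}(\tau,v\tau),
\end{equation}
so the first two terms are at least $-o(1)T$ by Lemma \ref{l:one}.

Next we bound $\wick{(n,vn)}$ by \eqref{eq:v1}. We claim $\Xi\lesssim\kappa^{-1/2}\langle T\rangle+h$, and apply \eqref{eq:var} with $t_{j_0}\in(h/2,h]$. For $j\leq j_0$, \eqref{eq:schur} applied to products of two orbitals and Theorem \ref{t2}(d) give
$$\int m\|\Pi_jv_y\Pi_j\|_2^2\,\rd y\lesssim\kappa^{-1/2}\Ex(\Pi_j)\lesssim\kappa^{-1/2}t_j .$$
For $j>j_0$ we have $\rho_{\Pi_j}\lesssim t_jh^{-3}\omega^{3/2}$, so $\int m\|v_y\Pi_j\|_2^2\lesssim t_j\kappa^{-1}h^3\int m\omega^{3/2}\lesssim\kappa^{-1}t_j$. The last two terms of \eqref{eq:var} contribute $\lesssim h$ by Lemmas \ref{l:m} and \ref{l:vac}. The contraction term is $\lesssim h$ by \eqref{eq:hardy}. Hence $\wick{(n,vn)}\geq-o(1)T-h^{1-\epsilon/2}$.

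Finally, with $a^<_x:=a((\Pi-P_0)_x)$, the terms with $v$ that contain $n_>$ are
$$\iint v(x,y)\,a_y^{>*}\Big[\tfrac12(a_x^>+2a_x^<)^*(a_x^>+2a_x^<)-a_x^{<*}a_x^<-\rho_{P_-}(x)\Big]a_y^>\,\rd x\,\rd y .$$
Since $v\geq0$, this is at least $-C\|v\rho_\Pi\|_\infty T=-o(1)T$. This proves the inequality. The Slater determinant of $P_-$ shows $E_\perp\leq0$.
\end{proof}

We now single out the finitely many modes through which the core responds strongly. By Lemma \ref{l:m}, the operator $m^{1/2}wm^{1/2}$ has Hilbert-Schmidt norm $\lesssim1$. Let $\lambda_\alpha$, $\alpha=1,\dots,J$, be its eigenvalues that are at least $h^\theta$, with real orthonormal eigenfunctions $f_\alpha$. Then $J\lesssim h^{-2\theta}$, and by rotation invariance the $f_\alpha$ contain only angular momenta up to $J$. Put
$$g_\alpha:=\lambda_\alpha^{-1/2}w(m^{1/2}f_\alpha),\qquad\tilde w:=w-\sum_\alpha g_\alpha\otimes g_\alpha .$$
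Then $0\leq\tilde w\leq w$ as forms, $\|m^{1/2}\tilde wm^{1/2}\|\leq h^\theta$, and $\int mg_\alpha g_{\alpha'}=\lambda_\alpha\delta_{\alpha\alpha'}$. For $z\in\rz^J$, the function $\varphi_z:=\sum z_\alpha g_\alpha$ is the potential of a charge with energy $|z|^2/2$. By the Schwarz inequality and Lemmas \ref{l:m} and \ref{l:vac},
\begin{equation}\label{eq:g}
\varphi_z^2\lesssim|z|^2h^{-\theta}\min\{h^3\omega,h^{2-2\beta}\},\quad\|P_+\varphi_zP_-\|_2^2\lesssim|z|^2h^{1-\theta},\quad\int m\varphi_z^2\lesssim|z|^2 .
\end{equation}

Until the end of the proof of Proposition \ref{p:main} we let $\vartheta:=h^\epsilon$ with an arbitrary fixed $\epsilon\in(0,\theta/4)$. The following lemma is the step that takes us below the correlation energy. It says that the polarization of the core cannot compensate the Coulomb energy of an external charge, with an error that is $o(h)$.

\begin{lemma}\label{l:screen}
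For $|z|\leq h^{-3/4}$ one has $B+n(\varphi_z)+\frac12(1-\vartheta)|z|^2\geq-h^{1+\theta}$.
\end{lemma}

\begin{proof}
Fix a vector $\psi_0$ in the Fock space over $P_\perp$. Minimize the expectation of the left side over $|z|\leq h^{-3/4}$ and over all $\psi=\Gamma(U)\psi_0$, where $U$ is a unitary of the finite-dimensional range of $\Pi-P_0$. The minimum is attained, and we may assume that it is negative. Write $\varphi=\varphi_z$. Lemma \ref{l:core}, applied to $(1-\vartheta)\varphi$, gives
$$\tfrac12\langle T\rangle+\vartheta\big(\tfrac14|z|^2+\langle n(\varphi)\rangle\big)\lesssim h .$$
Since $|\langle n(\varphi)\rangle|\lesssim|z|\langle T\rangle^{1/2}$, we get $\langle T\rangle\lesssim h$ and $|z|^2\lesssim h/\vartheta$. So $z$ is an interior point and
\begin{equation}\label{eq:z}
\langle n(g_\alpha)\rangle=-(1-\vartheta)z_\alpha .
\end{equation}
The minimum is therefore at least $-|z|^2/2$, and it remains to show $|z|^2\lesssim h^{1+2\theta}$.

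Let $b:=(P_+-P_>)\gamma_\psi P_-$, $b_\pm:=b\pm b^*$, and $Y:=\tr|e|b_+^2$. Since $\gamma_\psi^2\leq\gamma_\psi$, we have $Y\leq\langle T\rangle$. Lemma \ref{l:quasi} and a dyadic decomposition show that $1+h^2p^2\lesssim|e|/t$ as forms on the range of $\Pi-P_0$. Thus
$$\|b_\pm\|_2^2+\|hpb_\pm\|_2^2+\langle\cN\rangle\lesssim h^{-2\beta}.$$
Stationarity along $U=e^{sb_-}$ means that $\rd\Gamma(b_-)$ commutes with $H_\perp+n(\varphi)$ in expectation. Using $[b_-,P_-]=b_+$ and Wick's theorem, this reads
\begin{multline}\label{eq:brill}
2Y+\int\rho_{b_+}\big(w\langle n+n_>\rangle+\varphi\big)\\
=\langle X(K_{b_+}+[b_-,\varphi])\rangle+\int\big\langle\wick{(n+n_>)(y)X([b_-,w_y])}\big\rangle\rd y,
\end{multline}
with all one-particle operators compressed to $P_\perp$.

The right side is $O(h^{5/4})$. Indeed, $\|K_{b_+}\|_2\leq2h^3\|pb_+\|_2\lesssim h^{2-\beta}$ by Hardy's inequality, and $\|[b_-,\varphi]\|_2\lesssim h^{3/2-2\beta-\theta}$ by \eqref{eq:g}, so \eqref{eq:HS} controls the first term. For $\xi_y=[b_-,w_y]$ we have $\int m\|\xi_y\|_2^2\lesssim h^{2-4\beta}$ by Lemma \ref{l:m}, and $\|\xi_y\|_1\leq C(\tr\Pi)^{1/2}h^3\|pb_-\|_2\lesssim h^{1/2-\beta}$. So the second term is $\lesssim h^{3/2-3\beta}$ by \eqref{eq:HS}, \eqref{eq:v1}, and \eqref{eq:v3}.

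On the left, \eqref{eq:z} gives $w\langle n\rangle+\varphi=\tilde w\langle n\rangle+\vartheta\varphi$. By the Schwarz inequality $|\int f\rho_{b_+}|^2\lesssim Y\int mf^2$ for all $f$. Likewise $|\int f\langle n\rangle|^2\lesssim h\int mf^2$, and $\int\langle n_>\rangle\lesssim h$. With $\|m^{1/2}\tilde wm^{1/2}\|\leq h^\theta$ and Lemma \ref{l:m}, the integral on the left of \eqref{eq:brill} is thus $\lesssim Y^{1/2}(h^{1/2+\theta}+\vartheta|z|)$. We conclude that
$$Y\lesssim h^{1+2\theta}+\vartheta^2|z|^2 .$$

Conversely, $(1-\vartheta)|z|^2=-\langle n(\varphi)\rangle$ by \eqref{eq:z}. The part of $\gamma_\psi$ given by $b_+$ contributes $\lesssim Y^{1/2}|z|$ to this. The parts within $P_+$ and within $P_-$ contribute $O(\|\varphi\|_\infty\langle\cN\rangle)$, and the part between $P_>$ and $P_-$ contributes $O(\|P_+\varphi P_-\|_2\langle T\rangle^{1/2})$. Both are $O(h^{3/4}|z|)$ by \eqref{eq:g}. Hence $|z|^2\lesssim Y+h^{3/2}\lesssim h^{1+2\theta}+\vartheta^2|z|^2$. The last term can be absorbed since $\vartheta$ is a fixed positive power of $h$.
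\end{proof}

The charge in the window is an operator, but its components $A_\alpha:=\sigma_0(g_\alpha)$ almost commute. We can therefore measure them jointly, in the manner of von Neumann and of Arthurs and Kelly \cite{AK}.

\begin{lemma}\label{l:meas}
One has
$$(1+\tfrac\vartheta4)\Big|\sum_\alpha\langle A_\alpha n(g_\alpha)\rangle\Big|-\langle B\rangle-\frac12\sum_\alpha\langle A_\alpha^2\rangle\lesssim h^\theta(\langle B\rangle+h).$$
\end{lemma}

\begin{proof}
Let $A'_\alpha:=\pm(1+\vartheta/4)A_\alpha$. Since $\|g_\alpha P_0\|_2^2\leq t\lambda_\alpha\lesssim t$ and $\tr P_0\lesssim th^{-3}$, we have $\|A'_\alpha\|\lesssim h^{-1/2}$ and $\|[A'_\alpha,A'_{\alpha'}]\|\lesssim t$. Let $f\in L^2(\rz)$ be normalized, supported in $[-s,s]$, and such that $\|f'\|\leq C/s$, where $s:=(Jt)^{1/2}$. Then
$$(V\psi)(z):=f(z_J-A'_J)\cdots f(z_1-A'_1)\psi$$
defines an isometry that commutes with $B$ and $n(g)$, and $V\psi$ is supported in $|z|\leq h^{-3/4}$. Writing $f(z-A')=e^{-A'\partial_z}f$, Duhamel's formula shows that commuting $A'_\alpha$ through one factor costs $\lesssim t/s$. Hence $\|z_\alpha V-VA'_\alpha\|\lesssim s+Jt/s=2s$.

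Apply Lemma \ref{l:screen} to $(V\psi)(z)$, integrate over $z$, and replace $z_\alpha V$ by $VA'_\alpha$. By \eqref{eq:var} and \eqref{eq:g}, $\|n(g_\alpha)\psi\|^2\lesssim\langle T\rangle+h^{1-\theta}$, so the error in the linear term is $\lesssim Js(\langle T\rangle+h^{1-\theta})^{1/2}$. In the quadratic term we pay a factor $1+\vartheta/4$ and an error $\lesssim Js^2/\vartheta$. Both errors are admissible since $\theta\leq\beta/8$, and $(1-\vartheta)(1+\vartheta/4)^3\leq1$.
\end{proof}

\subsection{Lower Bound on the Energy -- Decoupling of the Window}

\begin{proof}[Proof of Proposition \ref{p:main}]
Call a term negligible if the modulus of its expectation is $\lesssim h^{\theta/2}(\langle\cG\rangle+h)$. Recall that $T\lesssim B+h$. By \eqref{eq:H},
\begin{multline*}
\cH=B+T_0+\wick{D(\sigma)}+\wick{(\sigma+\sigma_2,wn_>)}+\wick{(\sigma_2,w(\sigma+\tfrac12\sigma_2+n))}\\
+\wick{(n,\tilde w\sigma)}+\sum_\alpha\wick{n(g_\alpha)\sigma_1(g_\alpha)}+\sum_\alpha A_\alpha n(g_\alpha).
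\end{multline*}
We treat the five Wick products in turn.

(1) By \eqref{eq:wick} and Theorem \ref{t2}(d), $\|\wick{D(\sigma)}-D(\sigma)\|\leq C\Ex(\Pi')\lesssim t'$.

(2) Hardy's inequality and Lemma \ref{l:eig} give $\|w_yP_0\|_1\lesssim h^2\tr P_0\lesssim h^{2\beta}$. So the second product is negligible by \eqref{eq:v3}.

(3) We have $\int m\|\sigma(w_y)\psi\|^2\leq2\|m^{1/2}wm^{1/2}\|\langle D(\sigma)\rangle$. By \eqref{eq:var} with $j_0=0$ and Lemmas \ref{l:m} and \ref{l:vac}, $\int m\|(\frac12\sigma_2+n)(w_y)\psi\|^2\lesssim\langle T\rangle+h$. The contraction term in \eqref{eq:v2} is $\lesssim ht/t'$ by \eqref{eq:hardy}. So the third product is negligible.

(4) In \eqref{eq:v1} we now have $\Xi\leq2h^\theta\langle D(\sigma)\rangle$. Only blocks $A\leq\Pi'-P_0$ enter the contraction term, and for them
$$\Big(\int\|\xi_yA_y\|^2\rd y\Big)^{1/2}\leq\|K_AP_0\|_2+\sum_\alpha\|P_0g_\alpha Ag_\alpha\|_2 .$$
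Since $\rho_A\lesssim h^{-2}\omega^{1/2}$, \eqref{eq:K} gives $\|K_AP_0\|_2^2\lesssim h^{14/3}\tr P_0\lesssim th^{5/3}$. By \eqref{eq:g}, the square of the sum is $\lesssim J^2th^{2-2\beta-\theta}$. So the fourth product is negligible.

(5) Write $\sigma_1(g_\alpha)=X(\eta_\alpha)$. The function $g_\alpha$ changes angular momenta by at most $J$. Hence only the subshells counted in Theorem \ref{t2}(c), with $s=t$ and $s'=t'$, contribute to $\eta_\alpha$. They contain $\lesssim J^2h^{8\theta}th^{-3}$ orbitals $\phi$, and each has $\|g_\alpha\phi\|^2\lesssim h^{3-\theta}$ by \eqref{eq:g}. Therefore $\sum_\alpha\|\eta_\alpha\|_2^2\lesssim h^\theta t$, and by \eqref{eq:HS}
\begin{equation}\label{eq:res}
\sum_\alpha\|\sigma_1(g_\alpha)\psi\|^2\lesssim h^\theta(\langle T\rangle+h).
\end{equation}
Now \eqref{eq:v1} with $\xi_y=\sum g_\alpha(y)\eta_\alpha$ shows that the fifth product is negligible.

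Thus $\cH=\cG+\sum A_\alpha n(g_\alpha)$ up to a negligible term. Since $\frac12\sum\sigma(g_\alpha)^2\leq D(\sigma)$, \eqref{eq:res} gives $\frac12\sum A_\alpha^2\leq D(\sigma)$ up to a negligible term. By Lemma \ref{l:meas}, $\pm\sum A_\alpha n(g_\alpha)\leq(1-\vartheta/5)\cG$ up to a negligible term. We arrive at
$$\tfrac16h^\epsilon\cG-\zeta\leq\cH\leq3\cG+\zeta$$
for every $\epsilon\in(0,\theta/4)$ and small $h$.
\end{proof}

\subsection{Upper Bound on the Energy -- The Aufbau Principle}

\begin{lemma}\label{l:trial}
There is a state with exactly $N$ particles and $\langle\cG\rangle\leq2\zeta$.
\end{lemma}

\begin{proof}
Choose a core state with $\langle B\rangle\leq\zeta$ and a definite particle number $\tr P_-+k$. Then $|k|\leq\langle\cN\rangle\lesssim h^{-2\beta}$. Let $\phi_i$ be an orthonormal basis of the window taken from the subshells, with occupation numbers $\gamma_i$ in $\gamma$. The sum of the $\gamma_i$ is an integer. The function
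$$x\mapsto D\Big(\sum_i(x_i-\gamma_i)|\phi_i|^2\Big)+2\sum_ix_i(1-x_i)D(|\phi_i|^2)$$
is concave when two coordinates vary with their sum fixed. We start at $x_i=\gamma_i$ and move two fractional coordinates at a time, as in Bach's proof \cite{Ba} of Lieb's variational principle. This leads to $x_i\in\{0,1\}$ with the same sum and
$$D\Big(\sum_i(x_i-\gamma_i)|\phi_i|^2\Big)\leq\sum_iD(|\phi_i|^2)\leq\Ex(P_0)\lesssim t .$$
Only orbitals with $e=0$ have been changed.

Next we empty or fill $|k|$ orbitals in one of the subshells of Theorem \ref{t2}(b), so that the total particle number becomes $N$. Then $T_0\leq|k|t_*\lesssim t$. Since $D(|\phi_i|^2)\lesssim h^2$ by Hardy's inequality, the additional charge has energy $\lesssim k^2h^2\leq t$. In the product of this Slater determinant with the core state, the variance of $\sigma(g)$ is at most $C\|\Pi'g\Pi'\|_2^2$. Hence $\langle D(\sigma)\rangle\lesssim t+\Ex(\Pi')\lesssim t'$, and $t'/\zeta$ is a positive power of $h$.
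\end{proof}

\begin{proof}[Proof of Theorem \ref{t1} -- parts (i) and (iii)]
By Proposition \ref{p:main} and Lemma \ref{l:trial}, $E(N)=\cE_\HF(\gamma)+E_\perp+O(\zeta)$. Put
$$G(N'):=E(N')-E(N)-\mu(N'-N).$$
The proposition then yields
\begin{equation}\label{eq:support}
G(N')\geq-C\zeta\qquad\text{for all }N',
\end{equation}
which is (iii). It also yields $\langle\cG\rangle\lesssim|G(N')|+\zeta$ in every ground state $\Psi$ of $H_{N'}$.

Write $\zeta=h^{1+8\delta_1}$ and let $\eta:=h^{2+2\delta_1}$. For such a ground state,
\begin{equation}\label{eq:mis}
\tr\gamma_\Psi\chi_{\{e>\eta\}}+\tr(1-\gamma_\Psi)\chi_{\{e<-\eta\}}\leq\frac{\langle T_0\rangle}\eta+\frac{\langle T\rangle}t\lesssim\frac{|G(N')|+\zeta}\eta .
\end{equation}
For $N'=N$ the right side is $h^{-1+6\delta_1}$. Returning to the original units proves (i) with $\delta=\delta_1/4$.
\end{proof}

\subsection{The Ionization Energy}

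Removing one electron changes the energy by much less than we can resolve with the error $\zeta$, once $\mu$ is subtracted. We therefore move about $M:=\lfloor h^{-1+4\delta_1}\rfloor$ electrons along a polynomial family of states and differentiate. Note that $h^3M^2\leq\zeta$ and $\tr\Pi'\leq M^2$. Let $P_\eta:=\chi_{[-\eta,\eta]}(e)$ and $d:=\tr P_\eta$.

\begin{lemma}\label{l:move}
Assume $d\geq M$, and let $R$ be a function of $F$ with $|R|\leq\Pi'$. If $\varsigma$ is the density $g\mapsto\rd\Gamma(P_\eta gR)$ or its adjoint, then $\iint w(x,y)\varsigma(x)^*\varsigma(y)\,\rd x\,\rd y\lesssim h^3d^2$.
\end{lemma}

\begin{proof}
Expand $w$ in multipoles, and consider the orders $\ell$ with $L\leq\ell+1<2L$ for a dyadic $L\leq C/h$. In these we may replace $R$ by $RQ$, where $Q\leq\Pi'$ projects onto the subshells whose angular momentum is within $2L$ of one occurring in $P_\eta$. By Theorem \ref{t2}(a), $\tr Q\lesssim Ld+\min\{L^2,\tr\Pi'\}\leq2Ld$. After this replacement $\|\varsigma(x)\|\leq(\rho_{P_\eta}\rho_Q)^{1/2}$. The radial kernels are at most $Ch^3L^{-1}(rr')^{-1/2}$. So Bessel's inequality on the sphere bounds these multipoles by
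$$\frac{Ch^3}L\Big(\int r^{-1/2}(\rho_{P_\eta}\rho_Q)^{1/2}\rd x\Big)^2\leq\frac{Ch^3}L\,\tr Q\int\frac{\rho_{P_\eta}}r\,\rd x\lesssim h^3d^2 .$$
It remains to sum over the $O(|\log h|)$ values of $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1} -- part (ii)]
We use the results obtained so far for a slightly larger interval of $N/Z$, with $\mu=\mu_N$. Let $I(N):=E(N-1)-E(N)$.

\emph{Step 1: good values of $N$.} By \eqref{eq:support}, the second differences $E(N+M)+E(N-M)-2E(N)$ are at least $-C\zeta$, and $|E(N+M)-E(N)|\leq CM$. The sum of the second differences over $N$ telescopes to $O(M^2)=O(h^{-3}\zeta)$. Hence for all but $O(h^{-3+\delta_1})$ values of $N$ the second difference is at most $h^{-\delta_1}\zeta$. We call these values good and fix one of them.

By \eqref{eq:support}, $|G(N\pm M)|\leq Ch^{-\delta_1}\zeta$. Applying \eqref{eq:support} with an intermediate $N'$ as the base point, and testing at $N\pm M$, we find
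\begin{equation}\label{eq:good}
|G(N')|\leq Ch^{\delta_1}\eta M\quad\text{if }|N'-N|\leq M,\qquad|\mu_{N'}-\mu|\leq\eta\quad\text{if }|N'-N|\leq\tfrac M2 .
\end{equation}
By \eqref{eq:mis}, the ground states with $|N'-N|\leq M$ satisfy
$$\tr P_\eta\gamma_\Psi=N'-\tr\chi_{\{e<-\eta\}}+o(M).$$
Taking $N'=N\pm M$ shows $d\geq M$. It follows that either $\tr P_\eta\gamma_\Psi\geq d/3$ for all $|N'-N|\leq M/10$, or $\tr P_\eta(1-\gamma_\Psi)\geq d/3$ for all these $N'$.

\emph{Step 2: a one-sided bound.} In the first case, let $\Psi$ be such a ground state and let $\phi_i$ be an orthonormal basis of $P_\eta$. Adjoin $d$ empty auxiliary modes $\tilde a_i$, and apply the rotation $a(\phi_i)\mapsto\tau a(\phi_i)+\sqrt{1-\tau^2}\,\tilde a_i$. Let $f(\tau)$ be the expectation of $\cH$ in the resulting state. Each normally ordered monomial acquires one factor $\tau$ for every field from $P_\eta$. So $f$ is a polynomial of degree at most four, and
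\begin{equation}\label{eq:deriv}
f'(1)=2\sum_i\big\langle a^*(\phi_i)[a(\phi_i),\cH]\big\rangle\leq-2\big(I(N')+\mu\big)\tr P_\eta\gamma_\Psi
\end{equation}
by the variational principle for $N'-1$ particles.

We claim that $|f|\lesssim\eta M$ on $[1-M/d,1]$. By Proposition \ref{p:main} it suffices to bound the new expectation of $\cG$; the old one is $\lesssim\eta M$ by \eqref{eq:good}. The term $B$ is unchanged, and $T_0$ changes by at most $2\eta M$. Write $\sigma(g)=X(\xi)$ and $u:=1-(1-\tau)P_\eta$. Acting on $\Psi$, the rotated operator $\sigma(g)$ gives
$$\sigma(g)\Psi-(1-\tau)\,\rd\Gamma(P_\eta g\Pi'+u\Pi'gP_\eta)\Psi$$
plus a vector with one auxiliary particle and norm at most $\|\xi\|_2$. By Lemma \ref{l:move}, the new expectation of $D(\sigma)$ is thus $\lesssim\langle D(\sigma)\rangle+h^3M^2+\Ex(\Pi')\lesssim\eta M$. This proves the claim.

Markov's inequality for polynomials gives $|f'(1)|\lesssim\eta d$. By \eqref{eq:deriv},
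$$\big(I(N')+\mu\big)_+\lesssim\eta\qquad\text{for all }|N'-N|\leq M/10 .$$
In the second case we fill the auxiliary modes, which exchanges particles and holes. The only new term in $\sigma$ is the charge $(1-\tau^2)\rho_{P_\eta}$, whose energy is $\lesssim h^3M^2$ by Newton's theorem. We obtain $(I(N'+1)+\mu)_-\lesssim\eta$ for the same $N'$.

\emph{Step 3: conclusion.} The sum of $I(N')+\mu$ over $|N'-N|\leq M/20$ is a difference of two values of $G$, hence $O(\eta M)$ by \eqref{eq:good}. So either one-sided bound, together with \eqref{eq:good}, implies
$$\sum_{|N'-N|\leq M/20}|I(N')+\mu_{N'}|\lesssim\eta M .$$
The good values can be covered by $O(h^{-3}/M)$ such intervals with good centers. By Chebyshev's inequality, $|I(N)+\mu_N|\leq h^{2+\delta_1}$ with $\lesssim h^{-3+\delta_1}$ exceptions. In the original units this is (ii) with $\delta=\delta_1/4$.
\end{proof}

\end{document}
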